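# A trichotomy for group actions on the circle, and the conjectures of Bonatti and Frankel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group acting minimally on the circle is conjugate into $\mathrm{PSL}_2(\mathbb R)$, or preserves a measured lamination, or contains an element that contracts two disjoint arcs. Consequently, if every nontrivial element has at most two fixed points, the group is Möbius or splits over an abelian subgroup. This proves Bonatti's conjecture for finitely generated groups, provided HNN extensions are allowed, and we show by example that they must be allowed. We deduce Frankel's conjecture that closed hyperbolic 3-manifold groups have no hyperbolic-like actions, and extend it to closed negatively curved manifolds of every dimension at least three. We also disprove Frankel's two conjectures on product-covered flows and free actions on the plane.

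## 1. Introduction

All actions on $S^1=\mathbb R/\mathbb Z$ preserve orientation. A group $G\le \mathrm{Homeo}_+(S^1)$

- is *Möbius* if it is topologically conjugate into $\mathrm{PSL}_2(\mathbb R)$;
- is *Möbius-like* if each element is individually conjugate into $\mathrm{PSL}_2(\mathbb R)$;
- is *hyperbolic-like* if each nontrivial element has exactly two fixed points, one attracting and one repelling;
- *has at most two fixed points* if each nontrivial element does.

### Background

Frankel showed that a quasigeodesic flow without closed orbits on a closed hyperbolic 3-manifold $M$ would give a hyperbolic-like action of $\pi_1M$ on Calegari's universal circle ([F1], [F2, Theorem 3.2]). He then proved by another route that every quasigeodesic flow on $M$ has a closed orbit [F3]. That paper ends with three conjectures, each of which implies its main theorem.

- **I.** $\pi_1M$ has no hyperbolic-like action on the circle.
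- **II.** Every product-covered flow on $M$ has a closed orbit. A flow is *product-covered* if its lift to $\widetilde M$ is conjugate to the vertical flow on $\mathbb R^3$.
- **III.** $\pi_1M$ has no free cocompact action on the plane. The quotient need not be Hausdorff.

Frankel and Landry [FL] have since proved that quasigeodesic flows can be deformed to pseudo-Anosov flows. Their argument starts from the flow and does not address these conjectures.

Conjecture I belongs to an older problem. On the line, Hölder's theorem describes free actions, and Solodov's theorem describes actions with at most one fixed point. The next case is that of circle actions with at most two fixed points. The convergence group theorem [Tu, Hi, Ga, CJ] recognizes Möbius groups, but through a hypothesis on all *sequences* of elements. Kovačević [Ko] showed that a hypothesis on individual elements is not enough, by constructing free products that are Möbius-like but not Möbius. Bonatti conjectured that splitting is the only obstruction ([C1, Conjecture 1.12], [KT, Conjecture 1.1]):

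> A minimal non-Möbius group with at most two fixed points splits as an amalgamated product over an abelian subgroup.

To our knowledge, the best previous results are the following.

- Bonatti, Carnevale and Triestino [BCT] proved that a non-elementary group with at most two fixed points is Möbius if it is not locally discrete.
- Kim and Triestino [KT] proved that a non-elementary hyperbolic-like group generated by two non-cyclic abelian subgroups is their free product.
- Carnevale [C2] developed Kovačević's examples into a general amalgam construction.

### Results

Our main theorem makes no assumption on fixed points. Call a homeomorphism $h$ a *double attractor* if there are disjoint closed arcs $U,V$ with
$$h(U)\subset\operatorname{int}U,\qquad h(V)\subset\operatorname{int}V .$$
Such an $h$ is nontrivial and has at least four fixed points: one in $U$, one in $V$, and one in each complementary arc.

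**Theorem A.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be finitely generated and act minimally. Then at least one of the following holds.*

1. *$G$ is Möbius.*
2. *$G$ preserves a measured lamination, and acts without a global fixed point on the dual $\mathbb R$-tree.*
3. *$G$ contains a double attractor.*

A group *splits* over a subgroup if it is a nontrivial amalgam or an HNN extension over it. A *semiconjugacy* is an equivariant continuous monotone map of degree one.

**Theorem B.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be finitely generated, with at most two fixed points and no finite orbit. Then the action is semiconjugate to a faithful Möbius action, or $G$ splits over an abelian subgroup.*

**Corollary C.** *Let $\Gamma$ be the fundamental group of a closed negatively curved manifold of dimension $n\ge3$. Every faithful action of $\Gamma$ on $S^1$ with at most two fixed points is semiconjugate to a faithful Möbius action with dense image in $\mathrm{PSL}_2(\mathbb R)$. In particular, $\Gamma$ has no hyperbolic-like action.*

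This proves Conjecture I. With [F2, Theorem 3.2], it gives a new proof of the Closed Orbits Theorem of [F3].

Theorem B differs from Bonatti's wording in two ways. It assumes finite generation, and we do not treat infinitely generated groups. It also allows HNN extensions, which cannot be avoided.

**Theorem D.** *The group $\langle a,b\mid [a,b]^5\rangle$ has a faithful minimal Möbius-like action that is not Möbius. It is not a nontrivial amalgam over an abelian subgroup.*

Finally, Conjectures II and III are false. The example uses only classical facts about Anosov flows.

**Theorem E.** *Some closed hyperbolic 3-manifold carries a product-covered flow without closed orbits. Its fundamental group acts freely and cocompactly on the plane.*

### Method and quoted results

If $G$ is not a convergence group, some limit of its elements collapses an arc whose closure is not the whole circle. We take a minimal set in the orbit closure of the chord spanning that arc. If two chords of this set cross, we try to collapse the two ends of a chord one after the other. When this succeeds, recurrence produces a double attractor, much as it produces closed orbits in [F3]. When it fails, we obtain an invariant lamination. The absence of double attractors then yields an invariant measure. This last step is in the spirit of Levitt's theorem on non-nesting actions [Le], but does not need finite presentability.

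We use the following theorems.

**(Q1) Convergence group theorem** ([Tu, Ga, CJ] for discrete groups, [Hi] otherwise). Suppose every sequence in $G\le \mathrm{Homeo}_+(S^1)$ has a subsequence $g_n$ of one of two kinds: either $g_n$ converges uniformly to a homeomorphism, or there are points $p,q$ such that $g_n\to p$ locally uniformly off $q$ and $g_n^{-1}\to q$ locally uniformly off $p$. Then $G$ is Möbius.

**(Q2) Hölder and Solodov** (see [Gh, §6]). A subgroup of $\mathrm{Homeo}_+(\mathbb R)$ acting freely is abelian. If each nontrivial element has at most one fixed point, the group is metabelian.

**(Q3) Tarski** [Wa, Theorem 9.1]. Let $S$ be a commutative monoid, and write $s\le t$ if $s+r=t$ for some $r$. If $e\in S$ satisfies $(n+1)e\not\le ne$ for all $n$, there is an additive map $S\to[0,\infty]$ sending $e$ to $1$.

**(Q4) Rips, Sela, Guirardel** ([Gu], Main Theorem and the corollary following it). Let a finitely generated group act nontrivially and minimally by isometries on an $\mathbb R$-tree, with trivial pointwise arc stabilizers. Then the tree is a line, or the group splits over a cyclic (possibly finite or trivial) subgroup.

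## 2. Limits of group elements

A *limit of $G$* is a pointwise limit $F:\mathbb R\to\mathbb R$ of lifts $\tilde g_n$ of elements $g_n\in G$. It is nondecreasing and satisfies $F(t+1)=F(t)+1$. A *flat* of $F$ is a maximal nonempty open interval on which $F$ is constant. A flat has length at most $1$, and we call it *short* if its length is less than $1$. By monotonicity, the convergence is uniform on compact subsets of a flat.

**Lemma 2.1.** *If no limit of $G$ has a short flat, then $G$ is Möbius.*

*Proof.* Given a sequence in $G$, choose lifts with $\tilde g_n(0)\in[0,1)$. By Helly's selection theorem, pass to a subsequence with $\tilde g_n\to F$ and $\tilde g_n^{-1}\to F^*$ pointwise.

If $F$ or $F^*$ has a flat of length $1$, the subsequence is of the second kind in (Q1). Otherwise neither has a flat. Then $F$ is strictly increasing. It is also continuous, since $F^*$ would be constant on any interval that $F$ jumps over. So $F$ is a homeomorphism and the convergence is uniform. Now apply (Q1). ∎

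Let $X$ be the space of ordered pairs of distinct points of $S^1$.

**Lemma 2.2.** *Suppose $G$ is finitely generated, acts minimally on $S^1$, and has a limit with a flat. Then some compact subset of $X$ meets every $G$-orbit. Hence every nonempty closed invariant subset of $X$ contains a minimal one.*

*Proof.* There are a nondegenerate closed arc $I_0$ and elements $g_n$ such that $g_n(I_0)$ shrinks to a point $b$. By minimality, any open arc $J$ contains a point $kb$ with $k\in G$, and so contains $kg_n(I_0)$ for large $n$. Thus some translate of $J$ has length at least $|I_0|$.

Fix a finite symmetric generating set. Choose $0<\varepsilon<\min(|I_0|,\frac12)$ so that each generator maps arcs of length less than $\varepsilon$ to arcs of length at most $\frac12$. Let $J$ have length less than $\varepsilon$, and apply, one letter at a time, a word that expands $J$ to length at least $|I_0|$. The first time the length is at least $\varepsilon$, it is at most $\frac12$. So every orbit meets the compact set of pairs at distance at least $\varepsilon$.

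By compactness, a chain of nonempty closed invariant sets therefore has nonempty intersection. Zorn's lemma gives the last assertion. ∎

## 3. An invariant lamination

A *chord* is an unordered pair of distinct points of $S^1$. We draw it as a straight segment in the open disc $D$. Two chords *cross* if their four endpoints are distinct and alternate. A *lamination* is a nonempty closed set of pairwise noncrossing chords, called *leaves*. A *measured lamination* is a Radon measure on the space of chords whose support is a lamination.

**Proposition 3.1.** *Suppose $G$ is finitely generated, acts minimally on $S^1$, is not Möbius, and contains no double attractor. Then $G$ preserves a lamination.*

*Proof.* By Lemma 2.1, some limit $F=\lim\tilde g_n$ has a short flat. Let $f=\lim g_n$ be the induced map of $S^1$. The flat projects to an open arc $I$, running positively from $a$ to $a'$, and $I'=S^1\setminus\overline I$ is a nonempty open arc. Let $b$ be the value of $f$ on $I$. Since the flat is maximal, $f$ does not take the value $b$ on $I'$.

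Put $\alpha=(a,a')\in X$. By Lemma 2.2, choose a minimal closed invariant set
$$\mathcal M\subset\overline{G\alpha}\subset X .$$
If no two elements of $\mathcal M$ cross, the underlying chords form an invariant lamination and we are done. So assume that $\beta,\beta'\in\mathcal M$ cross.

The elements of $\mathcal M$ that cross $\alpha$ form two open subsets of $\mathcal M$, one for each direction of crossing:
$$\mathcal M_+=\mathcal M\cap(I\times I'),\qquad \mathcal M_-=\mathcal M\cap(I'\times I).$$
We use two observations.

**(a)** *If $(x,y)\in\mathcal M_+\cup\mathcal M_-$, then $(f(x),f(y))\in\mathcal M$.* Indeed $f(x)\ne f(y)$, and $\mathcal M$ is closed and invariant.

**(b)** *If finitely many elements of $\mathcal M$ cross a given element of $\mathcal M$, then a single element of $G$ carries them all to pairs crossing $\alpha$, with the same directions of crossing.* Indeed the given element is a limit of translates of $\alpha$, and crossing in a given direction is an open condition.

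The direction in which $\beta'$ crosses $\beta$ is opposite to the direction in which $\beta$ crosses $\beta'$. By (b), both $\mathcal M_+$ and $\mathcal M_-$ are nonempty.

*Step 1: if $(x,y)\in\mathcal M_+$, then $F$ is discontinuous at the lifts of $y$.*

Suppose it is continuous there. By (a), $(b,f(y))\in\mathcal M$. By minimality, some $k\in G$ moves this pair into $\mathcal M_-$, so that
$$kb\in I',\qquad kf(y)\in I .$$
Applying (a) again gives $(f(kb),b)\in\mathcal M$.

Choose closed arcs $U,J\subset I$ with $x\in\operatorname{int}U$ and $kf(y)\in\operatorname{int}J$. By continuity at $y$ and monotonicity, there is a closed arc $V\subset I'$ with $y\in\operatorname{int}V$ and
$$kg_n(V)\subset J\quad\text{for all large }n .$$

The open set $\operatorname{int}U\times\operatorname{int}V$ meets $\mathcal M$. By minimality, some $l\in G$ moves $(f(kb),b)$ into it. Fix $m$ so large that
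$$lg_m(kb)\in\operatorname{int}U,\qquad lg_m(J)\subset\operatorname{int}V .$$
As $n\to\infty$, the arcs $g_n(U)$ shrink to $b$. Hence, for large $n$, the element $lg_mkg_n$ maps $U$ into $\operatorname{int}U$ and $V$ into $\operatorname{int}V$. It is a double attractor, a contradiction.

*Step 2: $\mathcal M$ is discrete.*

A monotone function has countably many discontinuities. By Step 1, the second coordinate takes only countably many values on the nonempty locally compact space $\mathcal M_+$. By Baire's theorem it is constant on some nonempty open subset. By minimality it is locally constant on all of $\mathcal M$.

Exchanging the two coordinates, and the roles of $\mathcal M_+$ and $\mathcal M_-$, shows that the first coordinate is also locally constant. So $\mathcal M$ is discrete.

*Step 3: the elements of $\mathcal M$ crossing a given element of $\mathcal M$ have a common endpoint.*

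Let $\delta\in\mathcal M$ cross $\alpha$, and let $z$ be its endpoint in $I$. By (a), $g_n\delta$ converges in the discrete set $\mathcal M$. So $g_n(z)=b$ for all large $n$. Since each $g_n$ is injective, all such $\delta$ have the same endpoint $z$.

By (b), any finite family in $\mathcal M$ crossing a given element of $\mathcal M$ has a common endpoint. A chord has only two endpoints, so the same holds for the whole family.

*Step 4: some chord crosses none of its translates.*

Let $u$ be a common endpoint of all elements of $\mathcal M$ that cross $\beta$. It is an endpoint of $\beta'$. Let $v$ be a common endpoint of all those that cross $\beta'$. It is an endpoint of $\beta$. The chord $\gamma=uv$ is a side of the quadrilateral with diagonals $\beta$ and $\beta'$. Therefore:

> Every chord that crosses $\gamma$ crosses $\beta$ or $\beta'$.

An element of $\mathcal M$ crossing $\gamma$ would thus have $u$ or $v$ as an endpoint, which is incompatible with crossing $\gamma$. So no element of $\mathcal M$ crosses $\gamma$, and by invariance none crosses any translate $g\gamma$. In particular $g\gamma$ crosses neither $\beta$ nor $\beta'$, and hence does not cross $\gamma$. The closure of $G\gamma$ is an invariant lamination. ∎

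## 4. An invariant measure

We first fix some notation for a lamination $\Lambda$. For distinct leaves $\ell,\ell'$, let $(\ell,\ell')$ be the set of leaves separating them in $D$. It is open in $\Lambda$. Put $[\ell,\ell']=(\ell,\ell')\cup\{\ell,\ell'\}$, and call such sets *intervals*. Separation depends only on the cyclic order of endpoints, so homeomorphisms preserving $\Lambda$ take intervals to intervals.

For disjoint closed arcs $U,V$, the *box* $B(U,V)$ is the compact set of leaves with one end in each. Every leaf has a box neighbourhood, and every interval lies in a box. Parametrize $U$ counterclockwise and $V$ clockwise. Since leaves do not cross, the sum of the two parameters embeds $B(U,V)$ in $\mathbb R$. For $\ell,\ell'$ in the box, $[\ell,\ell']$ is exactly the corresponding order interval of the box.

**Proposition 4.1.** *Under the hypotheses of Proposition 3.1, $G$ preserves a lamination $\Lambda$ of one of two kinds:*

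1. *$\Lambda$ is locally finite in the space of chords; or*
2. *$G$ acts minimally on $\Lambda$, and preserves an atomless Radon measure with support $\Lambda$.*

*Proof.* By Proposition 3.1 and Lemma 2.2, there is an invariant lamination $\Lambda$ on which $G$ acts minimally. If one leaf is isolated, all are, and (1) holds. So assume that no leaf is isolated.

*Step 1: $\Lambda$ is totally disconnected.*

Otherwise some nondegenerate interval $[\ell,\ell']$ is connected. Its leaves then fill the region of $D$ between $\ell$ and $\ell'$. By minimality, every leaf lies strictly inside such an interval. So the union of the leaves is open as well as closed in $D$, and $\Lambda$ foliates $D$.

Then $\Lambda$ is a connected 1-manifold separated by each of its points, hence a line. As a leaf tends to either end of $\Lambda$, its length tends to zero and the half-discs beyond it are nested. It therefore converges to a point of $S^1$. The two limit points form a finite invariant set, contradicting minimality on $S^1$.

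*Step 2: if the leaves in some nonempty open subset of $\Lambda$ share an endpoint, then (1) holds for another lamination.*

By minimality, every leaf has a neighbourhood whose leaves share an endpoint. This *vertex* is unique, since no leaf is isolated. It is a locally constant, equivariant function of the leaf.

For each vertex $v$, let $\Lambda_v$ be the open and closed set of leaves with vertex $v$, and let $Z_v\subset S^1$ be the set of their endpoints. Then $Z_v$ is closed, and $Z_v\setminus\{v\}$ has no isolated points. Call the components of $S^1\setminus Z_v$ its *gaps*.

We claim that for distinct vertices $v,w$, the set $Z_w$ lies in the closure of one gap of $Z_v$. Let $z\in Z_w\setminus\{v,w\}$. The leaf $wz$ crosses no leaf of $\Lambda_v$, so the open arc between $w$ and $z$ that avoids $v$ is disjoint from $Z_v$. Thus $w$ and $z$ lie in the closure of a common gap. Since $w$ is not an isolated point of $Z_v$, it lies in the closure of at most one gap. Such points $z$ are dense in $Z_w\setminus\{w\}$, and the claim follows.

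Let $\Lambda'$ be the set of chords spanning a gap of some $Z_v$. It is invariant, and noncrossing by the claim. It is nonempty: $G$ fixes no point, so there are at least two vertices, and the claim provides a gap.

It remains to see that $\Lambda'$ is locally finite. If a gap of $Z_v$ has endpoints at distance at least $\varepsilon$, then some leaf of $\Lambda_v$ has endpoints at distance at least $\varepsilon/2$. By compactness, this happens for only finitely many $v$. Each $Z_v$ has only finitely many such gaps. This proves Step 2.

From now on, assume that the leaves with any given endpoint form a nowhere dense subset of $\Lambda$.

*Step 3: there is no nonempty open $O\subset\Lambda$ and sequence $h_j\in G$ such that $h_j(O)$ converges to a single leaf.*

Suppose $h_j(O)$ converges to a leaf $c$. By our assumption, $O$ contains leaves $\ell_1,\ell,\ell_2$ with six distinct endpoints and with $\ell\in(\ell_1,\ell_2)$. Let $U,V$ be the two disjoint closed arcs of $S^1$ lying between $\ell_1$ and $\ell_2$.

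The leaves with one end in $\operatorname{int}U$ and the other in $\operatorname{int}V$ form an open set containing $\ell$. By minimality this set contains $kc$ for some $k\in G$. For large $j$, the element $h=kh_j$ carries both $\ell_1$ and $\ell_2$ into it. The arcs $hU$ and $hV$ are the two arcs between $h\ell_1$ and $h\ell_2$. So one lies in $\operatorname{int}U$ and the other in $\operatorname{int}V$. Then $h^2$ is a double attractor, a contradiction.

*Step 4: construction of the measure.*

By Step 1, there is a nonempty compact open interval $K\subset\Lambda$. Call a map between compact open subsets of $\Lambda\times\mathbb N$ *piecewise-$G$* if its domain has a finite partition into compact open pieces, on each of which it has the form $(\ell,i)\mapsto(g\ell,i')$ for fixed $g,i,i'$. Let $S$ be the monoid of compact open subsets of $\Lambda\times\mathbb N$ modulo piecewise-$G$ bijections, with disjoint union as addition.

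Suppose $(n+1)[K]\le n[K]$ in $S$. Put $Y=K\times\{0,\dots,n\}$. Then there is a piecewise-$G$ injection $\tau:Y\to Y$ whose image misses $W=K\times\{0\}$. A compact open subset of $K$ is a finite disjoint union of compact open intervals, so we may take the pieces to be intervals. Let $E$ be the finite set of their extreme points.

The open sets $\tau^j(W)$, $j\ge0$, are pairwise disjoint. So there is $j_0$ such that they miss $E$ for all $j\ge j_0$. Choose a nonempty compact open interval $O\subset\tau^{j_0}(W)$. An interval disjoint from $E$ lies in a single piece, and its image under $\tau$ is again an interval. By induction, $\tau^j|_O$ is given by a single element $h_j\in G$.

The sets $\tau^j(O)$ are pairwise disjoint intervals in finitely many copies of a compact subset of $\mathbb R$. Their diameters therefore tend to zero, and a subsequence converges to a single leaf. This contradicts Step 3.

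By (Q3), there is a finitely additive invariant function $\mu$ on the compact open subsets of $\Lambda$ with $\mu(K)=1$. By minimality, each such subset is covered by finitely many translates of $K$, so $\mu$ takes finite values. It therefore extends to an invariant Radon measure. Its support is $\Lambda$, by minimality. It has no atoms, since every orbit meets $K$ in an infinite set. Thus (2) holds. ∎

## 5. Dual trees and the main theorems

**Lemma 5.1.** *Let $G$ act minimally on $S^1$ and preserve a lamination $\Lambda$ as in Proposition 4.1. Then $G$ acts without a global fixed point on the dual tree $T$, which is simplicial in case (1). If $G$ has at most two fixed points, pointwise stabilizers of nondegenerate arcs are abelian in case (1) and trivial in case (2).*

*Proof.* *Case (1).* The vertices of $T$ are the components of the complement of the leaves in $D$, and the edges are the leaves. The tree is determined by the separation relation, so $G$ acts on it.

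An invariant edge would give a finite orbit in $S^1$. The leaves bounding an invariant component would cut off disjoint open arcs whose union is a nonempty, proper, invariant open set. Both are impossible, so $G$ fixes no point of $T$.

An element fixing an edge pointwise preserves a leaf and each of its sides, so it fixes both endpoints. If $G$ has at most two fixed points, the group of such elements acts freely on an open arc between those endpoints. It is abelian by (Q2).

*Case (2).* Put $d(\ell,\ell')=\mu[\ell,\ell']$, and let $\pi:\Lambda\to T$ be the quotient by the relation $d=0$. Since leaves do not cross, $d$ satisfies the four-point condition. Since $\mu$ has no atoms, $\pi$ is continuous and maps $[\ell,\ell']$ onto a geodesic segment. So $T$ is a nondegenerate $\mathbb R$-tree, on which $G$ acts isometrically. This is the usual construction, as in [MS].

If $G$ fixed $o\in T$, then $\pi^{-1}(o)$ would be a nonempty proper closed invariant subset of $\Lambda$. So there is no global fixed point.

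Suppose $g$ fixes a nondegenerate segment $\pi[\ell,\ell']$ pointwise. The interval $[\ell,\ell']$ is uncountable, so it contains distinct leaves $m_1,m_2$ that are accumulated by leaves from both sides. For any leaf $m\ne m_i$, the open set $(m_i,m)$ is nonempty and so has positive measure. Thus $\pi^{-1}(\pi m_i)=\{m_i\}$, and $g$ preserves both $m_1$ and $m_2$. It also preserves their sides, so it fixes their endpoints. There are at least three of these. If $G$ has at most two fixed points, then $g=1$. ∎

**Proof of Theorem A.** If (1) and (3) fail, Proposition 4.1 and Lemma 5.1 give (2). In the locally finite case the measure is counting measure. ∎

**Proof of Theorem B.** Since there is no finite orbit, the action is semiconjugate to a minimal action [Gh, §5]. If $g$ fixes a point of the quotient circle, it preserves the preimage of that point. This preimage is a point or a closed arc, so it contains a fixed point of $g$. Hence the quotient action is faithful and has at most two fixed points. We may therefore assume that $G$ acts minimally and is not Möbius.

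There is no double attractor, so Proposition 4.1 and Lemma 5.1 apply. In case (1), subdivide the edges to remove inversions. Bass–Serre theory then gives a splitting over an abelian subgroup.

In case (2), pass to the minimal invariant subtree, which exists because $G$ is finitely generated and has no fixed point. Suppose this subtree is a line. Then $G$ embeds in $\mathrm{Isom}(\mathbb R)$, so it is amenable and preserves a probability measure on $S^1$. By minimality it is conjugate to a group of rotations, contrary to assumption. So (Q4) gives a splitting over a cyclic subgroup. ∎

**Proof of Corollary C.** The group $\Gamma$ is finitely generated, torsion-free and not virtually solvable, and $H_n(\Gamma;\mathbb Z/2)\neq0$. If the action had a finite orbit, a finite-index subgroup would fix a point and act on its complement with at most one fixed point. This contradicts (Q2).

Next, $\Gamma$ does not split over an abelian subgroup $C$. Such a $C$ is trivial or infinite cyclic, by Preissmann's theorem. The vertex groups of a splitting have infinite index. They are therefore fundamental groups of noncompact aspherical $n$-manifolds, and their $n$-th homology vanishes. The Mayer–Vietoris sequence would embed $H_n(\Gamma;\mathbb Z/2)$ in $H_{n-1}(C;\mathbb Z/2)$, which is zero since $n\ge3$.

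By Theorem B, the action is semiconjugate to one given by an embedding $\Gamma\to\mathrm{PSL}_2(\mathbb R)$. A subgroup of $\mathrm{PSL}_2(\mathbb R)$ that is not virtually solvable is discrete or dense. If $\Gamma$ were discrete, it would be the fundamental group of a hyperbolic surface, contradicting $H_n(\Gamma;\mathbb Z/2)\ne0$. So it is dense and contains a nontrivial elliptic element. That element has no fixed point in the original action either. ∎

## 6. HNN extensions are necessary

**Proof of Theorem D.** The group $G=\langle a,b\mid[a,b]^5\rangle$ is the fundamental group of the hyperbolic orbifold $\Sigma$, a torus with one cone point of order $5$. Put $c=[a,b]$.

Every splitting of $G$ over an abelian subgroup is dual to a simple closed geodesic of $\Sigma$ [GL, §5.1]. Every such geodesic is nonseparating. So these splittings are HNN extensions, and none is an amalgam.

*The tree.* Take a linear measured foliation of irrational slope on the torus, and lift it to the universal orbifold cover of $\Sigma$. Its leaf space is an $\mathbb R$-tree $T$. There are no closed leaves or saddle connections. Hence the branch points of $T$ correspond to the lifts of the cone point, their stabilizers are the conjugates of $\langle c\rangle$, and all other points have trivial stabilizer. In particular, each element of infinite order has an axis.

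At the point fixed by $c$ there are ten directions, corresponding to the sectors between consecutive prongs. Label them consecutively by $\mathbb Z/10$, so that $c$ acts by $j\mapsto j+2$. Every arc of $T$ contains the image of a transversal, and every half-leaf is dense in the torus. This has two consequences.

1. Every arc of $T$ passes through some branch point by way of two consecutive sectors.
2. Any two arcs of $T$ have subarcs related by an element of $G$. Hence every direction contains an end of some axis.

*The action.* Give the ten directions a new cyclic order, placing direction $j$ in position $3j\in\mathbb Z/10$. This order is $c$-invariant, so it extends equivariantly to all branch points.

Let $\mathcal E$ be the countable set of ends of axes. Order three distinct ends by the cyclic order of their directions at the centre of the tripod they span. This is a cyclic order, because a finite tree with cyclic orders at its vertices embeds compatibly in a disc. It is $G$-invariant.

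Consecutive sectors are not adjacent in the new order. By (1) and (2), the line joining two points of $\mathcal E$ has other points of $\mathcal E$ on both sides. So the order is dense, and $\mathcal E$ is order-isomorphic to $\mathbb Q/\mathbb Z$. The action on $\mathcal E$ extends to an action on $S^1$.

*Its dynamics.* Let $g$ have infinite order, with attracting and repelling ends $g^\pm$. For $e\in\mathcal E\setminus\{g^-\}$, the rays from a base point to $g^ne$ and to $g^+$ share longer and longer initial segments. Hence $g^ne\to g^+$ in the order topology. Since $\mathcal E$ is dense, $g$ fixes exactly the two points $g^\pm$ of $S^1$, one attracting and one repelling.

The element $c$ has order $5$ and rotation number $6/10=3/5$. Every torsion element is conjugate to a power of $c$. So the action is faithful and Möbius-like. A nonempty closed invariant set has more than one point, so it contains every $g^+$. Thus the action is minimal.

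Suppose it were Möbius. All rotation numbers lie in $\frac15\mathbb Z/\mathbb Z$, so the image in $\mathrm{PSL}_2(\mathbb R)$ is not dense. It is therefore discrete, and cocompact since $G$ is not virtually free. Any two faithful cocompact Fuchsian actions of $G$ are conjugate by a homeomorphism, possibly reversing orientation, since both are the action on $\partial G$. In the standard action $c$ has rotation number $\pm1/5$. This contradicts the value $3/5$. ∎

## 7. Product-covered flows without closed orbits

An Anosov flow on a 3-manifold is *$\mathbb R$-covered* if its lifted weak stable foliation has leaf space $\mathbb R$. We use two facts.

- Some closed hyperbolic 3-manifolds carry $\mathbb R$-covered Anosov flows [Fe].
- For such a flow, $\widetilde M$ is a trivial $\mathbb R$-bundle over the space of lifted orbits. That space is homeomorphic to the strip $\{|x-y|<1\}\subset\mathbb R^2$, with weak stable leaves corresponding to horizontal segments [Ba, Fe].

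**Proof of Theorem E.** Let $\varphi$ be such a flow on $M$. After passing to a double cover, assume that the strong stable foliation is orientable. Let $h$ be the unit-speed flow along it, the analogue of the horocycle flow. It is a continuous flow, as in [F3]. It has no closed orbits, since strong stable leaves are injectively immersed lines.

Lift the diagonal of the strip to a continuous curve $\sigma:\mathbb R\to\widetilde M$. This curve meets each lifted weak stable leaf exactly once. Define
$$\Psi:\mathbb R^3\to\widetilde M,\qquad \Psi(r,t,s)=\tilde h_s\bigl(\tilde\varphi_t(\sigma(r))\bigr).$$

The map $\Psi$ is continuous. It is surjective because a weak stable leaf is the union of the strong stable leaves through any one of its orbits.

It is also injective. The weak stable leaf through $\Psi(r,t,s)$ determines $r$. If two values of $t$ gave the same strong stable leaf, some $\tilde\varphi_{t_0}$ with $t_0>0$ would preserve that leaf. An iterate would contract the leaf and so fix a point of it, which is impossible because $\tilde\varphi$ has no closed orbits. So $t$ is determined. Finally $s$ is determined, because $h$ has no closed orbits.

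By invariance of domain, $\Psi$ is a homeomorphism. It conjugates translation in $s$ to $\tilde h$, so $h$ is product-covered.

The group $\pi_1M$ acts on the orbit space of $\tilde h$, which is the $(r,t)$-plane. A nontrivial element with a fixed point would give a closed orbit of $h$, so the action is free. The quotient is a continuous image of $M$, so it is compact. ∎
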